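# A short proof of the optimal round bound for finding a matroid basis

Claude

*Autonomous unpublished manuscript*

## Abstract

Khanna, Putterman and Song proved that a basis of an $n$-element matroid can be found in $O(n^{1/3}\log^{1/3}n)$ rounds of polynomially many independence queries. We give a short, elementary proof of the stronger bound $O((n/\log n)^{1/3})$. This matches the lower bound of Karp, Upfal and Wigderson up to a constant factor. The two main steps are a symmetry argument and an application of the Cauchy–Schwarz inequality.

## 1. Introduction

A matroid on $n$ elements is given by an oracle that reports whether a set is independent. In each *round*, an algorithm submits polynomially many queries, which may depend on the answers from earlier rounds. How many rounds are needed to find a basis?

**Previous results.** Karp, Upfal and Wigderson [KUW88] posed this question and gave an $O(\sqrt n)$-round algorithm. They also proved that $\Omega((n/\log n)^{1/3})$ rounds are necessary, even for randomized algorithms on partition matroids.

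Khanna, Putterman and Song improved the upper bound to $\widetilde O(n^{7/15})$ [KPS25], then to $\widetilde O(n^{3/7})$ [KPS26a], and finally to $O(n^{1/3}\log^{1/3}n)$ [KPS26b, Theorem 1.1], in each case with high probability. For partition matroids they obtained $O((n/\log n)^{1/3})$ [KPS26b, Appendix C]. To our knowledge, [KPS26b] contains the best previous bound for general matroids and its only known proof.

**Our result.** We give a simpler proof of the main theorem of [KPS26b]. The proof also removes the remaining gap of $\log^{2/3}n$.

> **Theorem.** There is a randomized algorithm that, given an independence oracle for any matroid on $n\ge2$ elements, makes $O(n^7)$ queries per round and always outputs a basis. With probability at least $1-2^{-n}$, it uses $O((n/\log n)^{1/3})$ rounds.

Together with the lower bound of [KUW88], this shows that the randomized round complexity of the problem is $\Theta((n/\log n)^{1/3})$.

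**What is simpler.** The proof in [KPS26b] has two main parts. We eliminate the first and shorten the second.

1. *Finding many elements that can be deleted together.* In [KPS26b] this requires a separate deletion algorithm. Its analysis rests on a theorem about subsampling dense set families, which in turn rests on an entropy-contraction inequality. We instead process every prefix of one random order. If the last element of a prefix lies on a circuit within that prefix, it can be deleted. These deletions never conflict, and symmetry counts them (Lemma 1).

2. *Bounding the length of a peeling process.* In [KPS26b] this uses "greedily-optimal" sets, removal of small circuits, median dependence times, hypergeometric estimates, and a recurrence for each dyadic size class. We peel off the union of the sampled circuits, and bound the number of steps by Cauchy–Schwarz and averaging (Lemmas 2 and 3).

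The proof assumes only textbook facts about matroids and probability.

**Credit.** Making progress by contraction and deletion is due to [KUW88], as is examining all prefixes in parallel. Peeling by means of the first circuits of random orders is due to [KPS25]. So is the observation that successive peeled sets become dependent at well-separated sampling rates. Using a polynomially small error to gain a logarithmic factor in that separation is due to [KPS26b]. Our symmetry argument is an instance of backwards analysis [Sei93]. Our Cauchy–Schwarz step is the standard testing bound through the Bhattacharyya (Hellinger) affinity [Bha43].

## 2. The algorithm

A *circuit* is a minimal dependent set. We use three standard facts about a matroid $M$; see [Oxl11, Chapters 1 and 3].

* **(F1)** If a dependent set $Q$ is obtained by adding one element to an independent set, then $Q$ contains exactly one circuit. That circuit is $\{x\in Q: Q\setminus\{x\}\text{ is independent}\}$.
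* **(F2)** In any order of the ground set, the elements that are not spanned by their predecessors form a basis. This is the greedy algorithm.
* **(F3)** Let $I$ be independent and let $X$ be disjoint from $I$. The sets $Y\subseteq X$ with $I\cup Y$ independent form a matroid on $X$, written $(M/I)|X$. If $I\cup X$ contains a basis of $M$, then the union of $I$ with any basis of $(M/I)|X$ is a basis of $M$.

A query to $(M/I)|X$ costs one query to $M$.

Given an order of a dependent set $A$, its *first circuit* is the unique circuit in the shortest dependent prefix. By (F1), one round of $O(|A|^2)$ queries finds it: query every prefix, and every prefix with one element removed. The same queries reveal whether $A$ is dependent at all.

Throughout, $n$ is the size of the original ground set, and
$$\varepsilon=\frac1{4n},\qquad N=\frac{2n}{\varepsilon^2}=32n^3 .$$
These values stay fixed in recursive calls. The following subroutine takes an unordered subset $A$ of the current matroid.

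> **Peel$(A)$**
>
> 1. While $A$ is dependent: draw $N$ independent, uniformly random orders of $A$, and remove from $A$ the union of their first circuits.
> 2. Return $A$.

Call one execution of the loop body a *pass*. A call with $k$ passes takes $k+1$ rounds. The output is independent, and every removed element lies on a circuit contained in the input set.

> **Basis$(M)$**
>
> 1. If the ground set is empty, return $\emptyset$. Otherwise draw a uniformly random order $e_1,\dots,e_m$ of it, and put $E_i=\{e_1,\dots,e_i\}$.
> 2. For all $i$ in parallel, and with fresh randomness, compute $I_i=\mathrm{Peel}(E_i)$.
> 3. Let $I$ be a largest set among $I_1,\dots,I_m$, and let $K=\{e_i: e_i\in I_i\}$.
> 4. Return $I\cup\mathrm{Basis}\big((M/I)|(K\setminus I)\big)$.

Call steps 1–3 on a nonempty ground set a *phase*.

## 3. Each phase removes a constant fraction of the elements

**Lemma 1.** *Basis always returns a basis, after at most $n$ phases. In a phase on $m$ elements,*
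$$\mathbb E\,|K\setminus I|\le \tfrac34m .$$

*Proof.* If $I$ is empty, then so is $K$. Hence $|K\setminus I|<m$ in all cases, and there are at most $n$ phases.

If $e_i\notin K$, then $e_i$ lies on a circuit inside $E_i$, so it is spanned by its predecessors. By (F2), $K$ contains a basis. Correctness follows from (F3) by induction.

Now condition on the set $E_i$. The element $e_i$ is then uniform in $E_i$. It is also independent of $I_i$, because Peel sees only the unordered set. Therefore
$$\Pr[e_i\in K]=\frac{\mathbb E|I_i|}{i}\le\frac{\mathbb E|I|}{i}.$$
There are $\lceil m/2\rceil$ indices $i>m/2$, and each is at least $\lceil m/2\rceil$. Summing over these indices, and bounding each remaining probability by $1$, gives
$$\mathbb E|K|\le m/2+\mathbb E|I| .$$
Finally, $|K\setminus I|$ is at most $|K|$ and at most $m-|I|$. Thus
$$2\,\mathbb E|K\setminus I|\le\mathbb E|K|+m-\mathbb E|I|\le 3m/2. \qquad\blacksquare$$

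## 4. Peeling is fast

Let $A$ be dependent. Say that $S\subseteq A$ *captures* $A$ if the first circuit of a uniformly random order of $A$ is contained in $S$ with probability at least $1-\varepsilon^2$. Such a set $S$ contains a circuit, so it is dependent.

**Lemma 2.** *The set removed in a pass on $A$ captures $A$ with probability at least $1-e^{-n}$.*

*Proof.* A fixed subset that does not capture $A$ contains all $N$ sampled circuits with probability at most $(1-\varepsilon^2)^N\le e^{-2n}$. There are at most $2^n$ such subsets, and $2^ne^{-2n}\le e^{-n}$. $\blacksquare$

The next lemma is a statement about fixed sets. The randomness in its proof is separate from that of the algorithm.

**Lemma 3.** *Let $A_1,\dots,A_k$ be dependent sets with $|A_1|\le m$. Suppose that $S_t$ captures $A_t$ for each $t\le k$, and that $A_{t+1}=A_t\setminus S_t$ for each $t<k$. Then*
$$k\le 3+4\,(m/\ln n)^{1/3}.$$

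*Proof.* We may assume $k\ge4$. Give the elements of $A_1$ independent uniform labels in $[0,1]$. For $X\subseteq A_1$ and $\theta\in[0,\pi/2]$, let $X(\theta)$ be the set of elements of $X$ with label at most $\sin^2\theta$. Define
$$f_t(\theta)=\Pr[S_t(\theta)\text{ is independent}].$$
The function $f_t$ is continuous and nonincreasing, with $f_t(0)=1$ and $f_t(\pi/2)=0$. Choose $\theta_t$ with $f_t(\theta_t)=\varepsilon$, and put $\theta_0=0$.

*Step 1: the thresholds $\theta_t$ increase.* We claim that
$$1-f_t(\theta_{t-1})\le\varepsilon\qquad(1\le t\le k).\tag{1}$$
This is clear for $t=1$. For $t\ge2$, order $A_{t-1}$ by its labels. This order is uniformly random; let $C$ be its first circuit.

If $S_t(\theta)$ is dependent, then so is the prefix $A_{t-1}(\theta)$, which therefore contains $C$. If in addition $S_{t-1}(\theta)$ is independent, then $C\not\subseteq S_{t-1}$. These two events involve disjoint sets of labels, so their probabilities multiply:
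$$\big(1-f_t(\theta)\big)\,f_{t-1}(\theta)\le\Pr[C\not\subseteq S_{t-1}]\le\varepsilon^2 .$$
Taking $\theta=\theta_{t-1}$ proves (1). In particular, $f_t(\theta_{t-1})\ge1-\varepsilon>f_t(\theta_t)$, so the gap $\delta_t=\theta_t-\theta_{t-1}$ is positive.

*Step 2: a small set needs a large gap.* Let $\mu$ and $\nu$ be the distributions of $S_t(\theta_{t-1})$ and $S_t(\theta_t)$. Both are product distributions, so
$$\sum_{X\subseteq S_t}\sqrt{\mu(X)\nu(X)}
=\big(\sin\theta_{t-1}\sin\theta_t+\cos\theta_{t-1}\cos\theta_t\big)^{|S_t|}
=(\cos\delta_t)^{|S_t|}.$$
By Cauchy–Schwarz, any family $\mathcal F$ of subsets contributes at most $\sqrt{\mu(\mathcal F)\nu(\mathcal F)}$ to this sum. The independent subsets have $\nu$-measure $\varepsilon$. The dependent subsets have $\mu$-measure at most $\varepsilon$, by (1). Hence
$$(\cos\delta_t)^{|S_t|}\le2\sqrt\varepsilon=n^{-1/2}.\tag{2}$$

*Step 3: averaging.* The sets $S_t$ are disjoint and the gaps sum to at most $\pi/2$, so
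$$\sum_{t=1}^k\left(\frac{|S_t|}{m}+\frac{2\delta_t}{\pi}\right)\le2 .$$
Thus some $t$ satisfies both $|S_t|\le2m/k$ and $\delta_t\le\pi/k<1$. For $0\le\delta\le1$ we have $\cos\delta\ge1-\delta^2/2\ge e^{-\delta^2}$. So for this $t$, inequality (2) gives
$$n^{-1/2}\ge e^{-|S_t|\delta_t^2}\ge e^{-2\pi^2m/k^3}.$$
Therefore $k^3\le4\pi^2m/\ln n\le 64\,m/\ln n$. $\blacksquare$

## 5. Proof of the theorem

Basis is correct by Lemma 1. Let $m_j$ be the number of elements left after $j$ phases, with $m_j=0$ after termination. Lemma 1 gives $\mathbb E\,m_j\le(3/4)^jn$.

Call a run *good* if every pass removes a set that captures its current set $A$. A run has at most $n$ phases, each with at most $n$ calls to Peel, each with at most $n$ passes. By Lemma 2, a run is good except with probability at most $n^3e^{-n}$. Every run takes at most $n(n+1)$ rounds, so runs that are not good contribute $O(1)$ to the expected number of rounds.

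The calls to Peel within a phase run in parallel. By Lemma 3, a good run therefore takes at most
$$Z=\sum_{j:\,m_j\ge1}\Big(4+4\,(m_j/\ln n)^{1/3}\Big)$$
rounds. Markov's inequality gives $\Pr[m_j\ge1]\le\mathbb E\,m_j$, and concavity gives $\mathbb E[m_j^{1/3}]\le(\mathbb E\,m_j)^{1/3}$. Hence
$$\mathbb E Z\le4\sum_{j\ge0}\min\{1,(3/4)^jn\}+4\Big(\frac n{\ln n}\Big)^{1/3}\sum_{j\ge0}(3/4)^{j/3}.$$
The first sum is $O(\log n)$ and the second is a constant. So Basis takes at most $T=O((n/\log n)^{1/3})$ rounds in expectation.

By Markov's inequality, a run finishes within $2T$ rounds with probability at least $1/2$. Run $n$ independent copies in parallel, and output the answer of the first to finish. The output is always a basis, and it arrives within $2T$ rounds with probability at least $1-2^{-n}$.

In any round, each of the $n$ copies has at most $n$ active calls to Peel. Each call examines $N=32n^3$ orders, using $O(n^2)$ queries per order. This is $O(n^7)$ queries per round. $\blacksquare$
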